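\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,mathptmx}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem*{remark*}{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\Rr}{\mathbf{R}}
\newcommand{\Cc}{\mathbf{C}}
\newcommand{\Qq}{\mathbf{Q}}
\newcommand{\Ff}{\mathbf{F}}
\newcommand{\Aa}{\mathbf{A}}
\newcommand{\Pp}{\mathbf{P}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ctwo}{{C_2}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sY}{\mathcal{Y}}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\id}{id}

\title[Thom classes and Pythagoras numbers]{Equivariant Thom classes and the Pythagoras number of $\Rr(x_1,\dots,x_n)$}
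\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A nonnegative real polynomial in $n\geq 2$ variables is a sum of squares
of rational functions. The number $p_n$ of squares needed has been known
since 1971 to lie between $n+2$ and $2^n$, and it has remained open
whether the lower bound is the true value.

We show that it is not. We prove that $p_n>15n/14$ for all $n$, and that
$p_n>n+2$ as soon as $n\geq 16$. The proof proceeds by
attaching equivariant classes to invariant cycles and reading off a power
of the generator of $H^*(B\Ctwo;\Ff_2)$ at the fixed points. We carry it
out with motives, where independent degenerations contribute independent
extra powers of this generator.
\end{abstract}

\maketitle

Let $p_n$ be the \emph{Pythagoras number} of $\Rr(x_1,\dots,x_n)$, that
is, the least $\ell$ such that every sum of squares in this field is a sum
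of $\ell$ squares. By E.~Artin's solution of Hilbert's 17th
problem~\cite{Artin}, it is the number of squares needed to write an
arbitrary nonnegative polynomial. J.W.S.~Cassels~\cite{Cassels} proved
that $p_{n+1}\geq p_n+1$, and A.~Pfister~\cite{Pf67} that $p_n\leq 2^n$.
In 1971 Cassels, W.J.~Ellison and Pfister~\cite{CEP} showed that $p_2=4$.
Hence
\[
n+2\leq p_n\leq 2^n\qquad (n\geq 2).
\]
As far as we know, neither bound has been improved since, for any $n$. In
particular it has been an open question whether $p_n=n+2$ for all
$n\geq 2$. See \cite[Ch.~7]{Pf95} and~\cite{BeSurvey} for accounts of the
problem.

Two geometric approaches are relevant here. Z.D.~Dai, T.Y.~Lam and
C.K.~Peng~\cite{DLP} bounded numbers of squares from below by means of the
Borsuk--Ulam theorem. J.-L.~Colliot-Th\'el\`ene~\cite{CT93} reproved
$p_2=4$ from the Noether--Lefschetz theorem, so that the one square gained
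over Cassels' bound $n+1$ is explained by the genericity of the
polynomial. Both arguments can be read as statements about the powers of
the class $u$ in $H^*(B\Ctwo;\Ff_2)=\Ff_2[u]$, where
$\Ctwo=\mathrm{Gal}(\Cc/\Rr)$. These powers also govern O.~Benoist's upper
bounds in low degree~\cite{BeLow}.

In~\cite{vH}, J.~van Hamel observed that an invariant cycle in a manifold
with an involution has an equivariant Thom class, and that the restriction
of this class to the fixed points is a polynomial in $u$ whose leading term
is prescribed by the codimensions. We use a simple case of that observation
in Lemma~\ref{lem:thom}. The purpose of this note is
to make the gain from genericity occur many times over. A
representation by $\ell$ squares gives an invariant algebraic cycle, hence
an equivariant class that restricts to $u^{\ell-1}$ at a fixed point. We
pair this class with $r$ invariant topological cycles of dimension $4$
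through that point, one at a time. Each pairing accounts for a factor
$u^4$. By genericity, each pairing also either accounts for one more factor
$u$, or lowers the motivic weight by $3$. The weight is at most $\ell/2$ to
begin with, so the first alternative must occur often.

\begin{maintheorem}
Let $f_1,\dots,f_r$ be positive definite real forms of degree $10$ in four
variables, whose coefficients, taken all together, are algebraically
independent over $\Qq$. Let $x^{(1)},\dots,x^{(r)}$ be disjoint sets of
four variables. If
\[
F=1+f_1(x^{(1)})+\dots+f_r(x^{(r)})
\]
is a sum of $\ell$ squares in $\Rr(x^{(1)},\dots,x^{(r)})$, then
\[
\ell\geq 1+\frac{30\,r}{7}.
\]
\end{maintheorem}

The equivariant classes are constructed in Section~\ref{sec:thom}.
Genericity enters in Section~\ref{sec:tori}, through
Lemma~\ref{lem:span} and Corollary~\ref{cor:div}. The two are combined in
Section~\ref{sec:proof}.

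Forms as in the theorem exist, since positive definiteness is an open
condition. Together with Cassels' inequality this gives the following.

\begin{corollary*}
For every $n\geq 1$ we have
\[
p_n\ \geq\ n+1+\frac{2}{7}\Bigl\lfloor\frac{n}{4}\Bigr\rfloor\ >\ \frac{15}{14}\,n .
\]
In particular $p_n>n+2$ for all $n\geq 16$, and $p_n-n$ is unbounded.
\end{corollary*}

\begin{remark*}
This does not determine $p_n$, and it leaves open whether Pfister's bound
is optimal. It does have a consequence for levels. If $a$ is a sum of
squares in a real field $K$ and needs at least $2^k$ of them, then
$K(\sqrt{-a})$ has level at least $2^k$ (\cite[Ch.~XI, \S2]{Lam}). So there
are nonreal function fields over $\Rr$ of level at least $2^k$ and of
transcendence degree $\lceil\frac{14}{15}2^k\rceil$, where the classical
bound gives $2^k-2$.
\end{remark*}

\section{Thom classes and motives with conjugation}\label{sec:thom}

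All homology groups and motives have coefficients in $\Ff_2$. For a
subfield $K\subset\Cc$ we write $\DM(K)$ for Voevodsky's category of
motives over $K$, viewed as a symmetric monoidal stable $\infty$-category
with unit $\one$, and $M(V)$ for the motive of a smooth variety $V$. Our
general references are~\cite{V00} and~\cite{MVW}. For $D\in\DM(\Cc)$ we put
\[
\Phi(D)=\RHom_{\DM(\Cc)}(\one,D).
\]
Let $\tau\colon\one\to\one(1)$ be the morphism given by the root of unity
$-1$; it is defined over $\Qq$. We will use the following results.

\begin{itemize}
\item[(A)] For $q\geq0$ the complex $\Phi(\one(q))$ is $\Ff_2$ in degree
$0$, generated by $\tau^q$. For $q<0$ it vanishes (\cite{V03}).

\item[(B)] For $V$ smooth over $\Cc$, Betti realisation gives a
quasi-isomorphism from $\Phi(M(V))$ to the singular chain complex
$C_*(V(\Cc))$ (\cite{SV}). So morphisms $\one[i]\to M(V)$ are the same as
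classes in $H_i(V(\Cc))$.

\item[(C)] For $V$ smooth and connected and $Q$ smooth and projective,
$\Hom(M(V),M(Q))=\CH^{\dim Q}(V\times Q)/2$. Composition with
$M(Q)\to\one$ takes a cycle to its degree over $V$ (\cite{V00}).

\item[(D)] Let $k\geq2$, $c=2^{k-1}-1$, and let $Q$ be the real projective
quadric defined by a sum of $2^k$ squares. Then
$M(Q)\cong\bigoplus_{i=0}^{c}R(i)[2i]$ in $\DM(\Rr)$, where $R$ becomes
$\one\oplus\one(c)[2c]$ over $\Cc$ (M.~Rost; see~\cite{KM}).
\end{itemize}

The group $\Ctwo$ acts on $\DM(\Cc)$. The motivic counterpart of Borel's
construction is the category of homotopy fixed points
\[
\sD=\DM(\Cc)^{h\Ctwo}.
\]
Motives over $\Rr$ give objects of $\sD$, and every object or morphism of
$\sD$ has an \emph{underlying} one in $\DM(\Cc)$. On $\sD$, both $\Phi$ and
Betti realisation take values in the derived category of
$\Ff_2[\Ctwo]$-modules, and for a real variety the quasi-isomorphism (B) is
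compatible with complex conjugation. We have
\begin{equation}\label{eq:hom}
\Hom_\sD(\one,D[p])=H^p(\Ctwo,\Phi(D)).
\end{equation}
Thus $u$ is a morphism $\one\to\one[1]$. By (A) and~\eqref{eq:hom}, an
object of $\sD$ with underlying motive $\one(q)[p]$ is isomorphic to
$\one(q)[p]$. Finally, let $E\in\sD$ be the motive of the real variety
$\operatorname{Spec}\Cc$, with underlying motive $\one\oplus\one$. Then
\begin{equation}\label{eq:coind}
\Hom_\sD(P,D\otimes E)=\Hom_{\DM(\Cc)}(P,D),
\end{equation}
and composing with the diagonal $\one\to E$ corresponds to passing to the
underlying morphism.

\subsection{The class of a sum of squares}

Consider a nonzero real polynomial $g$ that is weighted homogeneous of
degree $10$ for some positive integral weights, so that
$g(s\cdot x)=s^{10}g(x)$. The affine hypersurface
\[
Y_g=\{g=-1\}
\]
is smooth by Euler's relation. Let $N_g\in\sD$ be the cone of
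$M(Y_g)\to\one$, and let $\iota_g\colon\one\to N_g$ be the canonical
morphism. We may think of $N_g$ as the motive of affine space relative to
$Y_g$, and of $\iota_g$ as the inclusion of the origin.

\begin{lemma}\label{lem:join}
If $g$ and $h$ are two such polynomials in disjoint sets of variables,
there is a morphism $N_g\otimes N_h\to N_{g+h}$ in $\sD$ whose composite
with $\iota_g\otimes\iota_h$ is $\iota_{g+h}$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the affine curve $s^{10}+t^{10}=1$, and consider
\[
Y_g\times Y_h\times\Gamma\to Y_{g+h},\qquad
(x,x',(s,t))\mapsto(s\cdot x,\,t\cdot x').
\]
At $(1,0)\in\Gamma$ this map factors through $Y_g$, and at $(0,1)$ through
$Y_h$. These two points are joined by an arc in $\Gamma(\Rr)$, so by (B)
and~\eqref{eq:hom} they define the same morphism $\one\to M(\Gamma)$ in
$\sD$. We obtain a morphism $J\to M(Y_{g+h})$, where $J$ is the homotopy
pushout of
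\[
M(Y_g)\leftarrow M(Y_g\times Y_h)\to M(Y_h).
\]
It commutes with the maps to $\one$, because
$\Hom_\sD(M(Y_g\times Y_h)[1],\one)=0$; indeed, the weight zero motivic
cohomology of a smooth variety is concentrated in degree $0$. The cone of
$J\to\one$ is $N_g\otimes N_h$, so it remains to pass to cones.
\end{proof}

Let $f_1,\dots,f_r$ and $F$ be as in the theorem, with $r\geq1$. We write
$N_i=N_{f_i}$ and $\iota=\iota_{f_1}\otimes\dots\otimes\iota_{f_r}$.

\begin{lemma}\label{lem:class}
Suppose that $F$ is a sum of $\ell$ squares of rational functions. Put
$p=\ell-1$ and $q=\lfloor p/2\rfloor$. Then there is a morphism
\[
\xi\colon N_1\otimes\dots\otimes N_r\to\one(q)[p]
\]
in $\sD$ with $\xi\circ\iota\neq0$; in other words, $\xi\circ\iota=\tau^qu^p$.
\end{lemma}

\begin{proof}
Choose $k\geq2$ with $j:=2^k-\ell\geq1$, and put
\[
g=f_1(x^{(1)})+\dots+f_r(x^{(r)})+y_1^2+\dots+y_j^2,
\]
with new variables $y_i$ of weight $5$. The variety $Y_g$ is irreducible
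and dominates the space of the $x$-variables. On it we have
$F+\sum y_i^2=0$, which gives a rational map from $Y_g$ to the quadric $Q$
of (D). By (C), the closure of its graph defines a morphism
$M(Y_g)\to M(Q)$ commuting with the maps to $\one$. The map $M(Q)\to\one$
factors through the summand $R$, since motivic cohomology vanishes in
negative weights. The cone of $R\to\one$ has underlying motive
$\one(c)[2c+1]$. Hence we get a morphism
\[
N_g\to\one(c)[2c+1]
\]
whose composite with $\iota_g$ is the canonical map from $\one$ to that
cone.

This composite is nonzero. Otherwise $M(Q)\to\one$ would have a section in
$\sD$, and $\Ff_2[u]$ would inject into $H^*_\Ctwo(Q(\Cc))$. That is
impossible, as $\Ctwo$ acts freely on the manifold $Q(\Cc)$.

Over $\Cc$, the equation $y_1^2=-1$ defines two points and
$y_1^2+y_2^2=-1$ defines $\Gm$. So $N_{y_1^2}\cong\one[1]$ and
$N_{y_1^2+y_2^2}\cong\one(1)[2]$. Group the $y_i$ in pairs, with one left
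over if $j$ is odd. Then Lemma~\ref{lem:join} gives a morphism
\[
N_1\otimes\dots\otimes N_r\otimes\one(\lfloor j/2\rfloor)[j]\to N_g\to\one(c)[2c+1].
\]
Its composite with $\iota\otimes\id$ is nonzero, because the nonzero map
above factors through this composite. Since $2c+1-j=p$ and
$c-\lfloor j/2\rfloor=q$, a twist and a shift yield $\xi$.
\end{proof}

\subsection{An invariant cycle with one fixed point}

Let $f$ be one of the $f_i$. The $4$-disc
\[
\Delta=\{\sqrt{-1}\,x : x\in\Rr^4,\ f(x)\leq1\}\subset\Cc^4
\]
has its boundary in $Y_f(\Cc)$, and conjugation acts on it as $-1$. The
group $\mu_5$ of fifth roots of unity acts on $\Cc^4$ by scalars and
preserves $Y_f(\Cc)$. The union of the five discs $\zeta\Delta$, for
$\zeta\in\mu_5$, is a relative cycle that is invariant under conjugation
and has the origin as its only fixed point. By (B) it defines a morphism
\[
\theta_f\colon\one[4]\to N_f
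\]
in $\sD$. The boundary of this cycle lies in
\[
H_f:=H_3(Y_f(\Cc))^{\mu_5}.
\]

\begin{lemma}\label{lem:thom}
We have $\iota_f=\theta_f\circ u^4$.
\end{lemma}

\begin{proof}
By (B) and~\eqref{eq:hom} we may compute in $C_*(\Cc^4,Y_f(\Cc))$. The
equivariant Thom class of the origin in $\Delta$ is an isomorphism
$C_*(\Delta,\partial\Delta)\to\Ff_2[4]$, inverse to the fundamental class
$[\Delta]$. The origin has codimension $4$ in $\Delta$ and codimension $0$
in the fixed set, so by \cite[Lemma~1.2]{vH} this Thom class restricts to
$u^4$ at the origin. Hence $\iota_f=[\Delta]\circ u^4$.

Conjugation exchanges the other four discs in pairs. Their contribution to
$\theta_f$ therefore factors through the diagonal $\one[4]\to E[4]$, whose
composite with $u^4$ vanishes by~\eqref{eq:coind}.
\end{proof}

\begin{remarks}\leavevmode
\begin{enumerate}
\item Lemmas~\ref{lem:class} and~\ref{lem:thom} already give $p\geq4r$,
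which is Cassels' bound. Genericity has not been used so far, and without
it the bound is sharp: take each $f_i$ to be a sum of four squares of
quintics.
\item Lemma~\ref{lem:join} is a motivic form of the join construction for
Milnor fibres~\cite{Oka}. The class of degree $2c+1$ and weight $c$ in the
proof of Lemma~\ref{lem:class} comes from the same source as the one in
Voevodsky's proof of the Milnor conjecture~\cite{V03}.
\end{enumerate}
\end{remarks}

\section{Vanishing tori}\label{sec:tori}

In this section we forget the conjugation, and we do not distinguish a
complex variety from its space of complex points. Let $B$ be the affine
space of forms of degree $10$ in $x_1,\dots,x_4$, and let $B^0\subset B$ be
the complement of the discriminant. The varieties $Y_f$ are the fibres of a
smooth morphism $\sY\to B$. Over $B^0$ this is a locally trivial fibration,
so the groups $H_f$ form a local system there.

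Put $m=x_1^2x_2x_3x_4$ and $f_0=-m^2$. Then $Y_{f_0}=\{m=\pm1\}$ consists of
two copies of $\Gm^3$. They contain the $\mu_5$-invariant compact tori
\[
T_\pm=\{m=\pm1,\ |x_1|=\dots=|x_4|=1\}.
\]
For $f$ near $f_0$, the map $x\mapsto(-f(x))^{-1/10}x$, with the root taken
near $1$, moves $T_\pm$ into $Y_f$. This gives two classes $t_\pm\in H_f$.
For arbitrary $f\in B^0$, a \emph{vanishing torus} is a class in $H_f$
obtained from one of these by parallel transport in $B^0$.

\begin{lemma}\label{lem:span}
For every $f\in B^0$ the vanishing tori span $H_f$.
\end{lemma}

\begin{proof}
We may take $f$ general. Let $X$ be the double cover $y^2=-f(x)$ of
$\Pp^3$, and let $Z=\{y=0\}$ be its ramification surface. Then
$U:=X\setminus Z$ is the quotient $Y_f/\mu_5$. As $5$ is odd, we can
identify $H_f$ with $H_3(U)$. Let $\Lambda\subset H_3(U)$ be the span of the
vanishing tori. It is stable under monodromy. It is also stable under
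$y\mapsto-y$, which exchanges $t_+$ and $t_-$.

\smallskip
\emph{Step 1: local groups generate $H_3(U)$.}
Consider the pencil $f+\lambda x_1^{10}$, for $\lambda\in\Cc$. Its singular
members correspond to the critical points of $f(1,x_2,x_3,x_4)$. These are
nondegenerate, with distinct critical values. Near each of them the proper
family of pairs $(X,Z)$ has the form
\[
X_{\mathrm{loc}}=\{y^2+z_1^2+z_2^2+z_3^2=\eta\},\qquad
Z_{\mathrm{loc}}=X_{\mathrm{loc}}\cap\{y=0\},
\]
inside a small ball, with $\eta$ a local parameter. Put
$U_{\mathrm{loc}}=X_{\mathrm{loc}}\setminus Z_{\mathrm{loc}}$. Choose
disjoint paths from $0$ to the critical values. They transport the images
of the groups $H_3(U_{\mathrm{loc}})$ to subspaces $V_a\subset H_3(U)$, one
for each critical point $a$.

Let $W$ be the total space of the varieties $U$ over the pencil. By
Ehresmann's theorem and excision, as in~\cite{Lamotke}, the group
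$H_4(W,U)$ is the direct sum of the corresponding relative groups in the
small balls. So the kernel of $H_3(U)\to H_3(W)$ is contained in
$\sum_aV_a$.

We claim that $H_3(W)=0$. The open subset $\{x_1\neq0\}$ of $W$ is
$\Aa^3\times\Gm$. Its complement is the smooth divisor
$(Y'/\mu_5)\times\Aa^1$, where $Y'=\{f(0,x_2,x_3,x_4)=-1\}$. Now $Y'$ is
the Milnor fibre of an isolated surface singularity, hence simply
connected~\cite{Milnor}. Both outer terms of the Gysin sequence
\[
H_3(\Aa^3\times\Gm)\to H_3(W)\to H_1(Y'/\mu_5)
\]
therefore vanish. This proves the claim, so $H_3(U)=\sum_aV_a$.

Since $H_1(Z)=0$, the map $H_3(U)\to H_3(X)$ is onto. It follows that the
vanishing spheres $S_a$ of the pencil span $H_3(X)$.

\smallskip
\emph{Step 2: some vanishing torus is nonzero in $H_3(X)$.}
For this we may replace $f$ by $f_0+\varepsilon\sum x_i^{10}$, which lies in
$B^0$ for small $\varepsilon>0$. Then $X$ has the real equation
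\[
y^2=m^2-\varepsilon(x_1^{10}+\dots+x_4^{10}).
\]
The right hand side is negative on the boundary of the positive orthant of
$\Pp^3(\Rr)$. So the part of $X(\Rr)$ above the open positive orthant is a
closed $3$-manifold. The class $t_+$ is represented by the sheet
$y\approx m$ above the torus $\{|x_1|=\dots=|x_4|\}\subset\Pp^3$, of which
$T_+$ is a fivefold cover. The two cycles meet transversally in a single
point, above $(1:1:1:1)$.

\smallskip
\emph{Step 3: $\Lambda$ contains some $V_a$.}
The spaces $X_{\mathrm{loc}}$ and $Z_{\mathrm{loc}}$ are homotopy equivalent
to $S^3$ and $S^2$. So the Gysin sequence reads
\[
0\to H_2(Z_{\mathrm{loc}})\to H_3(U_{\mathrm{loc}})\to H_3(X_{\mathrm{loc}})\to0,
\]
and the vanishing sphere has exactly two lifts to $H_3(U_{\mathrm{loc}})$,
which together generate this group. To describe them, project
$X_{\mathrm{loc}}$ to the $y$-plane. The fibres contain $2$-spheres that
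shrink to points at $y=\pm\sqrt\eta$. Above an arc from $-\sqrt\eta$ to
$\sqrt\eta$ passing on one side of $0$, they sweep out a $3$-sphere in
$U_{\mathrm{loc}}$. The two sides give classes whose sum is the tube over
the generator of $H_2(Z_{\mathrm{loc}})$. These classes are therefore the
two lifts, and $y\mapsto-y$ exchanges them.

By Steps 1 and 2 and Poincar\'e duality on $X$, there are $t\in\Lambda$ and
a critical point $a$ with $t\cdot S_a=1$. The monodromy $\gamma_a$ of the
pair $(X,Z)$ around $a$ is supported in the small ball. So $\gamma_at-t$ is
the image of a class in $H_3(U_{\mathrm{loc}})$, and by the
Picard--Lefschetz formula this class is a lift of the vanishing sphere.
Thus $\Lambda$ contains the image of one lift. Being stable under
$y\mapsto-y$, it contains the images of both, so $V_a\subset\Lambda$.

\smallskip
The discriminant is irreducible, so the local degenerations, and with them
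the subspaces $V_a$, are conjugate under the monodromy of $B^0$
(see~\cite{Lamotke}). Hence $\Lambda$ contains all $V_a$, and Step 1 gives
$\Lambda=H_3(U)$.
\end{proof}

\begin{corollary}\label{cor:div}
Let $K\subset\Cc$ be a subfield and let $P$ and $D$ be geometric motives
over $K$. Let $f\in B$ have coefficients that are algebraically independent
over $K$. Then for every morphism
\[
\alpha\colon M(Y_f)\otimes P\to D
\]
in $\DM(\Cc)$ and every $t\in H_f$, the composite
$\alpha\circ(t\otimes\id)\colon P[3]\to D$ factors through
$\tau^3\colon D(-3)\to D$.
\end{corollary}

\begin{proof}
For a variety $S$ over $B$ we write $\sY_S=\sY\times_BS$. By the continuity
of motivic cohomology, $\alpha$ is defined over a finitely generated
$K$-subalgebra of $\Cc$ containing the coefficients of $f$. By algebraic
independence the spectrum of this algebra dominates $B_K$, and after
shrinking it is smooth over $B_K$. We extend scalars to $\Cc$, and cut down
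by hypersurfaces through the tautological complex point. This gives a
connected \'etale $B$-scheme $S$, a point $s\in S$ above $f$, and a morphism
\[
\tilde\alpha\colon M(\sY_S)\otimes P\to D
\]
in $\DM(\Cc)$ that restricts to $\alpha$ on the fibre above $s$.

By (B), the composite $\alpha\circ(t\otimes\id)$ depends only on the image
of $t$ in $H_3(\sY_S)$. It suffices to show that this image is the Betti
realisation of a morphism
\begin{equation}\label{eq:toric}
t'\colon\one(3)[3]\to M(\sY_S).
\end{equation}
Indeed, by (B) the image is then $t'\circ\tau^3$, so that
$\alpha\circ(t\otimes\id)$ is the product of $\tau^3$ and
$\tilde\alpha\circ(t'\otimes\id)$.

Let $B^1\subset B^0$ be a dense Zariski open subset over which $S$ is
finite. Parallel transport along a path in $S$ above $B^0$ does not change
the image of a class in $H_3(\sY_S)$. So we may move $s$ slightly and assume
that it lies above $B^1$. Choose a line through $f_0$ that meets $B^1$, and
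on it a small punctured disc around $f_0$ contained in $B^1$. By
Lemma~\ref{lem:span}, and since $\pi_1(B^1)\to\pi_1(B^0)$ is onto, we may
assume that $t$ is obtained from $t_+$ or $t_-$ along a path in $B^1$ coming
from this punctured disc. Lift the path to $S$ so that it ends at $s$. Its
starting point lies on a branch above $f_0$ of the preimage of the line.

We thus find a smooth curve $\bar L\to B$ and a point $o\in\bar L$ above
$f_0$, such that $L=\bar L\setminus\{o\}$ lies in $S$ and such that $t$ is
homologous in $\sY_S$ to the class $t_\pm$ in a fibre close to $o$.
Shrinking $\bar L$, we may assume that there is a uniformiser $\pi$ at $o$
that is invertible on $L$. Consider the composite
\[
M(Y_{f_0})(1)[1]\to M(\sY_L)\xrightarrow{(\id,\pi)}
M(\sY_L)\otimes M(\Gm)\to M(\sY_L)(1)[1].
\]
The first map is the boundary in the Gysin triangle of the smooth divisor
$Y_{f_0}\subset\sY_{\bar L}$, and the last comes from
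$M(\Gm)=\one\oplus\one(1)[1]$. In homology, the composite takes the tube
over a cycle in $Y_{f_0}$ and cuts it by $\{\arg\pi=\text{constant}\}$. That
is, it moves the cycle into a nearby fibre.

Removing the twist and shift, we get a morphism $M(Y_{f_0})\to M(\sY_S)$
that sends $[T_\pm]$ to the image of $t$. The class $[T_\pm]$ is the
realisation of the summand $\one(3)[3]$ of $M(\Gm^3)$. This
gives~\eqref{eq:toric}.
\end{proof}

\begin{remarks}\leavevmode
\begin{enumerate}
\item Detecting classes with finite coefficients on a very general variety
by a toric degeneration and monodromy goes back to O.~Gabber's appendix
to~\cite{CT02}; see also~\cite{BO}. Results of the same kind were obtained
by $p$-adic methods in~\cite{BE}. What matters for us is that
Corollary~\ref{cor:div} allows arbitrary motives $P$ and $D$ over $K$, so
that it can be applied repeatedly.
\item The argument below resembles the ghost lemma for triangulated
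categories~\cite{Chr}. Here the ghosts are the equivariant morphisms whose
underlying morphism vanishes modulo $\tau^3$.
\end{enumerate}
\end{remarks}

\section{Proof of the theorem}\label{sec:proof}

We first introduce an object of $\sD$ that plays the role of the ideal
$(\tau^3,u)$. Let $C$ be the cone of $\tau^3\colon\one(-3)\to\one$. Tensoring
$\one\to C$ with the diagonal $\one\to E$, we define $I$ by the exact
triangle
\[
I\to\one\to C\otimes E .
\]
By~\eqref{eq:coind} it has the following property:
\begin{itemize}
\item[$(*)$] a morphism $P\to D$ in $\sD$ lifts to $I\otimes D$ if its
underlying morphism factors through $\tau^3\colon D(-3)\to D$.
\end{itemize}
The underlying motive of $I$ is the fibre of the diagonal map
$\one\to C\oplus C$, that is,
\begin{equation}\label{eq:I}
\one(-3)\oplus C[-1].
\end{equation}
In particular it is a geometric motive defined over $\Qq$.

We claim that for all $j\geq0$ and all integers $q$,
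\begin{equation}\label{eq:range}
H^i\bigl(\Phi(I^{\otimes j}(q))\bigr)=0\qquad\text{for } i<j-\lfloor q/3\rfloor .
\end{equation}
For $j=0$ this follows from (A). For $j>0$, by~\eqref{eq:I} the complex
$\Phi(I^{\otimes j}(q))$ is the direct sum of
$\Phi(I^{\otimes(j-1)}(q-3))$ and the fibre of
\[
\tau^3\colon\Phi(I^{\otimes(j-1)}(q-3))\to\Phi(I^{\otimes(j-1)}(q)).
\]
By induction, the source of this map has its cohomology in degrees
$\geq j-\lfloor q/3\rfloor$, and the target in degrees
$\geq j-1-\lfloor q/3\rfloor$. So both summands satisfy~\eqref{eq:range}.

Now suppose that $F$ is a sum of $\ell$ squares. Let $p=\ell-1$,
$q=\lfloor p/2\rfloor$ and $\xi$ be as in Lemma~\ref{lem:class}. For
$0\leq j\leq r$ put $P_j=N_{j+1}\otimes\dots\otimes N_r$, so that
$P_r=\one$. Pairing $\xi$ with the first $j$ invariant cycles gives, after a
shift,
\[
\xi_j=\xi\circ(\theta_{f_1}\otimes\dots\otimes\theta_{f_j}\otimes\id)\colon\
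P_j\to\one(q)[p-4j].
\]
We show by induction on $j$ that $\xi_j$ lifts along
$I^{\otimes j}\to\one$ to a morphism
\[
\tilde\xi_j\colon P_j\to D_j:=I^{\otimes j}(q)[p-4j].
\]

For $j=0$ there is nothing to prove. Assume that
$\tilde\xi_{j-1}\colon N_j\otimes P_j\to D_{j-1}$ has been constructed. Let
$K$ be the field generated by the coefficients of $f_{j+1},\dots,f_r$. The
underlying motives of $P_j$ and $D_{j-1}$ are geometric and defined over
$K$, and the coefficients of $f_j$ are algebraically independent over $K$.
A complex point of $Y_{f_j}$ exhibits the underlying motive of $N_j$ as a
direct summand of $M(Y_{f_j})[1]$. Under this inclusion $\theta_{f_j}$
corresponds to its boundary, which lies in $H_{f_j}$. So
Corollary~\ref{cor:div} shows that the underlying morphism of
\[
\tilde\xi_{j-1}\circ(\theta_{f_j}\otimes\id)\colon P_j[4]\to D_{j-1}
\]
factors through $\tau^3$. By $(*)$ this morphism lifts to
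$I\otimes D_{j-1}=D_j[4]$, and a shift gives $\tilde\xi_j$.

By Lemmas~\ref{lem:thom} and~\ref{lem:class} we have
\[
\xi_r\cdot u^{4r}=\xi\circ\iota\neq0 .
\]
Hence $\xi_r$ is nonzero, and so is its lift
\[
\tilde\xi_r\in H^{p-4r}\bigl(\Ctwo,\Phi(I^{\otimes r}(q))\bigr).
\]
By~\eqref{eq:range} this forces $p-4r\geq r-\lfloor q/3\rfloor$. Since
$q\leq p/2$, we obtain
\[
5r\leq p+\lfloor q/3\rfloor\leq\frac{7}{6}\,p .
\]
Therefore $\ell=p+1\geq1+30r/7$. \qed

\end{document}
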